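\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Positive Commutators and Local Rigidity of Heisenberg Nilflows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth flow is geometrically rigid if its topological conjugacies with other smooth flows are automatically smooth. Fayad, and Forni and Kanigowski, conjectured that Diophantine Heisenberg nilflows have this property. We prove the local form of this conjecture in dimension three: a homeomorphism homotopic to the identity that conjugates such a nilflow to a nearby smooth flow is a $C^\infty$ diffeomorphism. The perturbed flow is not assumed to preserve a volume or a fibration. As a consequence, the Diophantine skew-shift of the two-torus is locally rigid. The linearized conjugacy equation has infinitely many obstructions, and two tools are used to control them. The first is an integral identity of E.~Hopf's type, which extracts an $L^2$ estimate from the mere existence of a topological conjugacy. The second is a positive commutator estimate, which turns $L^2$ approximate solutions of the linearized equation into smooth ones.
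\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Results and Organization of the Paper}
The purpose of this paper is to extend the local linearization theorem of Arnold and Moser from linear flows on tori to Heisenberg nilflows. Fix an integer $q\ge1$, and let $\Gamma$ be the group of affine maps of $\R^3$ generated by
$$
(t,x,y)\mapsto(t+1,x,y),\qquad (t,x,y)\mapsto(t,x+1,y+t),\qquad (t,x,y)\mapsto(t,x,y+1/q).
$$
The quotients $M=\Gamma\backslash\R^3$ are the compact Heisenberg nilmanifolds of dimension three. The vector fields
$$
X=\partial_t+\alpha\partial_x+x\partial_y,\qquad P=\partial_x,\qquad Z=\partial_y
$$
descend to $M$. They satisfy $[P,X]=Z$, and $Z$ commutes with $X$ and $P$. Up to a constant rescaling of time and a translation in $x$, the minimal nilflows on $M$ are the flows of $X$ with $\alpha$ irrational \cite{AGH}. We call $\alpha$ \emph{Diophantine} if, for some $\gamma>0$ and some integer $\tau\ge1$,
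\begin{equation}\label{Dio}
|j+k\alpha|\ge\gamma\,(|j|+|k|)^{-\tau}\qquad\text{for all }(j,k)\in\Z^2\setminus\{0\}.
\end{equation}
The flow of a vector field $V$ is denoted by $\varphi^V_s$.

\begin{theorem}\label{Main}
Let $\alpha$ be Diophantine. There are an integer $r=r(\tau)$ and a number $\eps_*>0$ for which the following holds. Let $V$ be a $C^\infty$ vector field on $M$ with $\|V-X\|_{C^r}<\eps_*$, and let $H$ be a homeomorphism of $M$ homotopic to the identity.
\begin{enumerate}
\item If $H\circ\varphi^V_s=\varphi^X_s\circ H$ for all $s\in\R$, then $H$ is a $C^\infty$ diffeomorphism.
\item If $H$ maps the orbits of $V$ onto those of $X$, then $V$ is $C^\infty$ conjugate to a smooth time-change of $X$.
\end{enumerate}
\end{theorem}

In discrete time, no assumption on the homotopy class is needed.

\begin{corollary}\label{Skew}
Let $\alpha$ be Diophantine and let $T(x,y)=(x+\alpha,y+x)$ on $\T^2=\R^2/\Z^2$. If a $C^\infty$ diffeomorphism $F$ of $\T^2$ is sufficiently $C^{r+1}$ close to $T$, then every homeomorphism $H$ with $H\circ F=T\circ H$ is a $C^\infty$ diffeomorphism.
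\end{corollary}

\begin{proof}
After a translation in $x$, we may take $T$ to be the return map $(x,y)\mapsto(x+\alpha,y+x+\alpha/2)$ of $X$ to $\{t=0\}$, with $q=1$. The action of $H$ on homology commutes with that of $T$. After replacing $H$ by some $T^k\circ H$, this action is therefore $\pm\mathrm{Id}$.

Lift the three maps to $\R^2$, keeping $F$ close to $T$. Then $H\circ F=T\circ H+(m,n)$ with $m,n\in\Z$, and the mean advance of $F$ in the variable $x$ is $\pm(\alpha+m)$. This number is close to $\alpha$ and $2\alpha\notin\Z$, so the sign is $+$ and $m=0$. Replacing the lift $H$ by $H+(n,0)$, we obtain $H\circ F=T\circ H$ on $\R^2$.

Write $F=T\circ(\mathrm{Id}+u)$, and fix a smooth function $\vartheta$ equal to $0$ near $0$ and to $1$ near $1$. The curves $s\mapsto\varphi^X_s(0,z+\vartheta(s)u(z))$, $0\le s\le1$, are the integral curves of a smooth vector field $V$ on $M$. This field is $C^r$ close to $X$ and has return map $F$. The homeomorphism $\varphi^V_s(0,z)\mapsto\varphi^X_s(0,H(z))$ of $\R^3$ conjugates $V$ to $X$ and commutes with $\Gamma$. It therefore induces a conjugacy on $M$ homotopic to the identity, and Theorem \ref{Main} applies.
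\end{proof}

\begin{remark}
The arithmetic condition is optimal. For a Liouville number $\alpha$, a lacunary Fourier series gives a continuous function $v(t,x)$ which is not $C^1$, while $Xv$ is smooth and arbitrarily small. The map $(t,x,y)\mapsto(t,x,y-v)$ then conjugates $X+(Xv)Z$ to $X$. The homotopy condition in Theorem \ref{Main} fixes the rotation vector, as in the Arnold--Moser theorem. We make no attempt to optimize $r$.
\end{remark}

The paper has two parts. Part \ref{Part1} is linear. Section \ref{sec:2} sets up smoothing operators on $M$, and Section \ref{sec:3} proves a positive commutator estimate over an arbitrary skew product $X+gZ$ close to $X$. Part \ref{Part2} is nonlinear. Section \ref{sec:4} reduces the perturbed flow to a skew product, Section \ref{sec:5} proves rigidity among skew products, and Section \ref{sec:6} combines the two. The next two subsections describe the context and the ideas.

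\subsection{Geometric Rigidity and Invariant Distributions}
Arnold \cite{Arnold} and Moser \cite{Moser} proved that Diophantine translations of tori are locally rigid. On the circle the result is global, by the theorem of Herman \cite{Herman} and Yoccoz \cite{Yoccoz}. Khanin \cite{Khanin} proposed a general rigidity conjecture for systems without fast recurrence. Forni and Kanigowski \cite{FK} disproved it, and showed in particular that rigidity fails among time-changes of horocycle flows. They conjectured instead that Diophantine Heisenberg nilflows, and more generally Diophantine nilflows of step two, are $C^\infty$ geometrically rigid. They report that Fayad proposed the same conjecture. As evidence, they proved rigidity among time-changes of a Heisenberg nilflow, and among circle extensions of it. In both cases the problem reduces to the linear cohomological equation over the nilflow.

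Theorem \ref{Main} settles the conjecture for all small perturbations of three-dimensional Heisenberg nilflows, with conjugacies homotopic to the identity. The conjecture in \cite{FK} is stated without a smallness assumption, and we prove nothing about large perturbations or about higher dimensions. To our knowledge, the local statement was not previously known for any nilflow on a nilmanifold other than a torus.

The difficulty is that the equation $Xu=f$ has infinitely many independent obstructions, namely the invariant distributions of Flaminio and Forni \cite{FF06,FF07}. A KAM scheme needs all of them to be negligible at each step. On a torus there is only the mean, which is controlled by the rotation vector. For parabolic actions of higher rank the commutation relations control the obstructions, as in the work of Damjanovi\'c and Tanis \cite{DT} and of Damjanovi\'c, Fayad and Saprykina \cite{DFS}. For interval exchanges and translation flows, only finitely many obstructions occur in each finite regularity; see \cite{MMY,Forni} for stability in finite codimension and \cite{GU} for rigidity in genus two. In our case the only information is the existence of $H$, which comes with no modulus of continuity and is not assumed close to the identity.

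\subsection{Conjugate Points and Positive Commutators}
After a change of time, $V=X+fP+gZ$. Its orbits solve
\begin{equation}\label{ODE}
\dot x=\alpha+f(t,x,y),\qquad \dot y=x+g(t,x,y).
\end{equation}
For $f=g=0$ these are the equations of a uniformly accelerated particle with position $y$, and two distinct trajectories $y(t)$ meet at most once. We show that this property survives a topological conjugacy, so \eqref{ODE} has no conjugate points. We then use the argument of Hopf \cite{Hopf} and Green \cite{Green}, which was adapted to billiards and symplectic twist maps in \cite{Bialy,BM}. It produces a measurable invariant line field, whose slope $w$ solves a Riccati equation. We integrate this equation against Haar measure, although that measure is not invariant. A cancellation gives
$$
\|w\|_{L^2}\le3\|\partial_xf\|_{L^2},
$$
with no term involving $g$. Thus $w$ solves the linearization at $X+gZ$ up to an error quadratic in $f$.

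The invariant distributions of $X+gZ$ are not explicit, and we do not compute them. Instead, we write the linearized equation in terms of a self-adjoint operator $L_g$. This operator has a positive commutator, in the sense of Mourre \cite{Mourre}, with three independent vector fields. It follows that $w$ can be truncated at a low frequency with a very small error. This yields a convergent KAM scheme, which removes $f$ and keeps $g$. For the resulting skew product, a count of crossings shows that the invariant measure has an $L^2$ density, and the commutator estimate shows that the density is smooth.

Several of these ideas have precedents. Regularity of eigenvectors under a Mourre estimate is known in spectral theory \cite{CGH}, and Mourre's method was applied to Koopman operators of skew products in \cite{Tiedra}. Dolgopyat and Krikorian \cite{DK} used a dynamical hypothesis to control obstructions along a KAM scheme. Section \ref{sec:5} is a nonlinear relative of the results of Avila and Krikorian \cite{AK} on monotonic $\mathrm{SL}(2,\R)$ cocycles.

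\part{Toolbox of Positive Commutators}\label{Part1}

\section{Review of Analysis on the Nilmanifold}\label{sec:2}

A homeomorphism homotopic to the identity has a lift to $\R^3$ commuting with $\Gamma$, so it lifts to the finite cover corresponding to $q=1$. We therefore assume $q=1$ from now on. All constants may depend on $\alpha,\gamma,\tau$.

\subsection{Norms and Fiber Averages}
Integrals over $M$ are taken with respect to the probability measure $dt\,dx\,dy$, which is preserved by $X$, $P$ and $Z$. We write $u_x=Pu$ and $u_y=Zu$. We denote by $|u|_j$ the largest supremum norm of the derivatives of $u$ of order at most $j$ along $X,P,Z$. The norm of the Sobolev space $H^j(M)$, $j\in\Z$, is $\|u\|_j$, and $\|u\|=\|u\|_0$. Since $\dim M=3$,
$$
|u|_j\le C_j\|u\|_{j+2},\qquad \|u\|_{-2}\le C\|u\|_{L^1}.
$$

The manifold $M$ is a circle bundle over the torus with coordinates $(t,x)$. We set
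$$
\bar u=\int_0^1u\,dy,\qquad u^\circ=u-\bar u,\qquad L^2_\circ=\{u\in L^2(M):\bar u=0\}.
$$
A bar never denotes complex conjugation. On functions with $\bar u=0$, the inverse $Z^{-1}$ is bounded in every Sobolev norm and commutes with $X$ and $P$. For a distribution $b$ on the base torus, \eqref{Dio} gives
\begin{equation}\label{Base}
\Big\|b-\int b\Big\|_j\le C_j\|Xb\|_{j+\tau}.
\end{equation}

\subsection{Changes of Variable}
If $U\in C^\infty(M)$ and $|U|_1\le1/2$, then $\Phi_U(t,x,y)=(t,x+U,y)$ is a diffeomorphism of $M$. It transforms $V=X+fP+gZ$ into $X+f_+P+g_+Z$, where
\begin{equation}\label{Change}
f_+=(f+VU)\circ\Phi_U^{-1},\qquad g_+=(g-U)\circ\Phi_U^{-1}.
\end{equation}
We use the standard product and composition estimates (see \cite{Hamilton}): for $j\ge1$,
\begin{equation}\label{Comp}
\begin{gathered}
|uv|_j\le C_j(|u|_j|v|_0+|u|_0|v|_j),\\
|u\circ\Phi_U^{\pm1}|_j\le C_j(|u|_j+|u|_1|U|_j),\qquad
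|u\circ\Phi_U^{\pm1}|_1\le(1+C|U|_1)|u|_1.
\end{gathered}
\end{equation}

\subsection{Smoothing Operators}
The vector fields
$$
A_1=P,\qquad A_2=P+Z,\qquad A_3=P+X
$$
form a frame, and $[A_\nu,X]=Z$ for $\nu=1,2,3$. The operators $D_\nu=-iA_\nu$ are self-adjoint, and $e^{isD_\nu}$ is composition with the flow of $A_\nu$. Fix a smooth even function $\beta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $K\ge1$ put
$$
J_K=\beta(D_3/K)\,\beta(D_2/K)\,\beta(D_1/K).
$$
This is a contraction of $L^2$. It preserves real functions, and commutes with $Z$ and with $u\mapsto\bar u$. On functions of $(t,x)$ it is a Fourier multiplier that fixes the constants.

\begin{lemma}\label{Smoothing}
For integers $j,j'\ge0$ and a smooth function $a$,
\begin{align}
\|J_Ku\|_j&\le C_{j,j'}K^{j+j'}\|u\|_{-j'},\label{J1}\\
\|u-J_Ku\|+\|u-J_K^*u\|&\le CK^{-1}\|u\|_1,\label{J2}\\
\|[J_K,a]u\|&\le CK^{-1}|a|_1\|u\|.\label{J3}
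\end{align}
\end{lemma}

\begin{proof}
Consider the products $\chi_3(D_3/K)\chi_2(D_2/K)\chi_1(D_1/K)$ with $\chi_\nu\in C_c^\infty(\R)$. Each of them is bounded on $L^2$ uniformly in $K$. The fields $A_1,A_2$ commute and $Z=A_2-A_1$ is central, so $K^{-1}Z$ times such a product is a sum of two such products. Moreover $[A_\mu,A_\nu]\in\{0,\pm Z\}$, and
$$
[A_\mu,\chi(D_\nu/K)]=-iK^{-1}[A_\mu,A_\nu]\,\chi'(D_\nu/K).
$$
Multiplying a product on either side by $K^{-1}A_\mu$ therefore gives a linear combination of products, with coefficients bounded in $K$. Iterating this proves \eqref{J1}.

For \eqref{J2}, write $1-\beta_3\beta_2\beta_1=(1-\beta_3)+\beta_3(1-\beta_2)+\beta_3\beta_2(1-\beta_1)$, where $\beta_\nu=\beta(D_\nu/K)$, and use $\|(1-\beta_\nu)u\|\le K^{-1}\|A_\nu u\|$. The adjoint is treated in the same way. Finally, \eqref{J3} follows from Lemma \ref{Expansion} with $k=1$, applied to each factor.
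\end{proof}

\section{The Linearized Operator over a Skew Product}\label{sec:3}

\subsection{A Self-Adjoint Form}
Let $g\in C^\infty(M)$ be real. For $w\in L^2_\circ$ we define the distribution
$$
L_gw=Z^{-1}Xw+(gw)^\circ,\qquad\text{so that}\qquad ZL_gw=Xw+Z(gw).
$$
On the eigenspace $\{Z=2\pi in\}$, the operator $L_0$ is $(2\pi in)^{-1}$ times the skew-adjoint operator $X$. Hence $L_0$ is self-adjoint on the domain $\{w\in L^2_\circ:L_0w\in L^2\}$. Since $L_g-L_0$ is bounded and symmetric, $L_g$ is self-adjoint on the same domain.

In this section $A$ is any one of $A_1,A_2,A_3$, $D=-iA$, and $\chi_K$ stands for $\chi(D/K)$. The relation $[A,X]=Z$ gives
$$
e^{isD}L_g\,e^{-isD}=s+L_{g\circ\varphi^A_s}.
$$
The derivatives of this family at $s=0$ are the bounded operators
$$
G_1w=\big((1+Ag)w\big)^\circ,\qquad G_jw=\big((A^jg)w\big)^\circ\quad(j\ge2).
$$
By Lemma \ref{Expansion} with $k=1$,
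\begin{equation}\label{J4}
\|[J_K,L_g]w\|\le CK^{-1}(1+|g|_1)\|w\|.
\end{equation}
This holds first for smooth $w$, and then for every $w\in L^2_\circ$ by \eqref{J1} and density.

\subsection{The Positive Commutator Estimate}
\begin{proposition}\label{Mourre}
Let $k\ge2$, $B\ge1$, $K\ge N\ge1$, and put $\lambda=N/K$. Assume that
\begin{equation}\label{Hypg}
|Ag|_0\le\tfrac12,\qquad |A^jg|_0\le BN^{j-1}\quad(2\le j\le k).
\end{equation}
If $w\in L^2_\circ$ and $L_gw\in L^2$, then
$$
\|\one_{K\le|D|\le2K}\,w\|^2\le C_{k,B}\Big(\lambda^{k-1}\|w\|^2+K\|w\|\,\|\one_{|D|\ge K/2}\,L_gw\|\Big).
$$
\end{proposition}

\begin{proof}
Here $O(\cdot)$ refers to operator norms on $L^2_\circ$. We have $G_1\ge1/2$ and $G_j=O(N^{j-1})$. Let $m$ be a smooth function with $m'\in C_c^\infty(\R)$. By Lemma \ref{Expansion}, $m_K$ preserves the domain of $L_g$, and
\begin{equation}\label{Exp}
iK[m_K,L_g]=\sum_{j=1}^{k-1}\frac{(-i)^{j-1}}{j!}K^{1-j}G_j\,(m^{(j)})_K+O(\lambda^{k-1}).
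\end{equation}

Take real functions $\chi,\tilde\chi\in C_c^\infty(\{|\xi|>1/2\})$ with $\tilde\chi=1$ near the support of $\chi$, and let $m(\xi)=\int_0^\xi\chi^2$. Expand $[\tilde\chi_K,G_j]$ to order $k-j$ by Lemma \ref{Expansion}. All derivatives of $\tilde\chi$ vanish on the support of $m^{(j)}$, so
$$
(1-\tilde\chi_K)G_j(m^{(j)})_K=-[\tilde\chi_K,G_j](m^{(j)})_K=O(K^{j-k}N^{k-1}).
$$
Thus each term of the sum in \eqref{Exp} can be multiplied by $\tilde\chi_K$ on both sides, at the cost of $O(\lambda^{k-1})$. The terms with $j\ge2$ are $O(\lambda)$, and the first term is $G_1\chi_K^2=\chi_KG_1\chi_K+O(\lambda)$. Consequently
$$
iK[m_K,L_g]=\chi_KG_1\chi_K+\tilde\chi_K\,O(\lambda)\,\tilde\chi_K+O(\lambda^{k-1}).
$$
By self-adjointness, $|\langle[m_K,L_g]w,w\rangle|\le2\|w\|\,\|m_KL_gw\|$. The function $m$ is bounded and vanishes on $[-1/2,1/2]$. Using $G_1\ge1/2$, we obtain
$$
\|\chi_Kw\|^2\lesssim\lambda\|\tilde\chi_Kw\|^2+\lambda^{k-1}\|w\|^2+K\|w\|\,\|\one_{|D|\ge K/2}L_gw\|.
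$$
Apply this inequality $k-1$ times along a fixed nested sequence of cutoffs, the first of which equals $1$ on $\{1\le|\xi|\le2\}$. This proves the proposition.
\end{proof}

\subsection{Regularity and Truncation}
\begin{corollary}\label{Regularity}
Let $g\in C^\infty(M)$ with $|g|_1\le1/10$. If $w\in L^2_\circ$ and $L_gw$ is smooth, then $w$ is smooth.
\end{corollary}

\begin{proof}
Proposition \ref{Mourre} with $N=1$ gives $\|\one_{K\le|D_\nu|\le2K}w\|^2=O(K^{1-k})$ for every $k$ and $\nu$. Summing over dyadic $K$ shows that $A_\nu^jw\in L^2$ for all $j$. The operator $A_1^{2j}+A_2^{2j}+A_3^{2j}$ is elliptic, so $w\in H^{2j}$ for all $j$.
\end{proof}

In the next statement, the error depends on the ratio $N/K$ only through a high power. This allows $K$ to be a very small power of $1/\eps$.

\begin{corollary}\label{Truncation}
Let $0<\eps,\theta\le1$ and $(N/K)^{k-1}\le\eps^4$, and assume \eqref{Hypg} for $A=A_1,A_2,A_3$. Suppose that $w,F,e\in L^2_\circ$ satisfy
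$$
L_gw=F+e,\qquad \|w\|\le B\eps,\qquad \|F\|_k\le BN^{k-1},\qquad \|e\|\le B\eps^{1+\theta}.
$$
Then $\|L_gJ_Kw-F\|\le C_{k,B}\,\eps^{1+\theta/8}$.
\end{corollary}

\begin{proof}
We have $\|\one_{|D|\ge K/2}F\|\lesssim K^{-k}N^{k-1}\le\eps^4$. Proposition \ref{Mourre} therefore gives
$$
\|\one_{K\le|D|\le2K}w\|^2\lesssim K\eps^{2+\theta}.
$$
The derivatives of $\beta$ are supported in $\{1\le|\xi|\le2\}$. So \eqref{Exp} with $m=\beta$ yields $\|[\beta_K,L_g]w\|\lesssim\eps^{1+\theta/2}$. It follows that
$$
L_g\beta_Kw-F=\beta_Ke-(1-\beta_K)F-[\beta_K,L_g]w
$$
has norm $\lesssim\eps^{1+\theta/2}$. Thus $\beta_Kw$ satisfies the hypotheses with $\theta/2$ in place of $\theta$, and with a larger $B$. Apply this successively with $D=D_1,D_2,D_3$.
\end{proof}

\part{Local Rigidity}\label{Part2}

\section{Reduction to a Skew Product}\label{sec:4}

\subsection{The Reduction Theorem}
Let $V=X+fP+gZ$ be smooth. The variational equation of \eqref{ODE} along an orbit is
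\begin{equation}\label{Jacobi}
\tfrac{d}{dt}\delta x=f_x\,\delta x+f_y\,\delta y,\qquad
\tfrac{d}{dt}\delta y=(1+g_x)\,\delta x+g_y\,\delta y.
\end{equation}

\begin{definition}
The field $V$ is \emph{admissible} if it has the following two properties.
\begin{enumerate}
\item[(a)] It has no conjugate points: for every nonzero solution of \eqref{Jacobi} along any orbit, $\delta y$ vanishes at most once.
\item[(b)] Along some orbit in $\R^3$, $x(t)/t\to\alpha$ as $t\to+\infty$.
\end{enumerate}
\end{definition}

The maps $\Phi_U$ leave $t$ and $y$ unchanged and move $x$ by a bounded amount, so they preserve admissibility. Since $M$ is compact and connected, (b) implies that $f$ vanishes somewhere.

\begin{theorem}\label{Reduction}
There are $r=r(\tau)$ and $\eps_0>0$ such that, if $V$ is admissible and $|f|_r+|g|_r\le\eps_0$, then
$$
(\Phi_U)_*V=X+g_\infty Z
$$
for some $U,g_\infty\in C^\infty(M)$ with $|U|_1\le1/2$ and $|g_\infty|_1\le1/10$.
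\end{theorem}

\subsection{Hopf's Identity}
\begin{lemma}\label{HopfLemma}
Let $V$ be admissible with $|f|_1,|g|_1\le1/10$, and put $a=1+g_x$. There is a bounded Borel function $w$ on $M$ such that, in the sense of distributions,
\begin{equation}\label{Ric}
Xw+Z(gw)=f_y+E,\qquad E=2f_xw-aw^2-P(fw).
\end{equation}
It satisfies
\begin{equation}\label{HopfId}
\int aw^2=2\int f_xw,\qquad \|w\|\le3\|f_x\|.
\end{equation}
\end{lemma}

\begin{proof}
Where $\delta y\ne0$, the slope $w=\delta x/\delta y$ of a solution of \eqref{Jacobi} satisfies
\begin{equation}\label{RicODE}
\dot w=f_y+(f_x-g_y)w-aw^2.
\end{equation}
The right-hand side is at most $-w^2/2$ when $|w|\ge1$.

For $p\in M$ and $T>0$, let $w_T(p)$ be the slope at $p$ of a nonzero solution with $\delta y=0$ at $\varphi^V_{-T}(p)$. This slope starts from $+\infty$, and by (a) it is finite at all later times. Hence $w_T$ is continuous. It decreases with $T$, because solutions of \eqref{RicODE} do not cross. We have $w_T\le1$ for $T\ge2$. We also have $w_T\ge-1$, since a solution below $-1$ blows up in finite forward time.

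The limit $w=\lim_{T\to\infty}w_T$ is thus a Borel function with $|w|\le1$. By bounded convergence it solves \eqref{RicODE} along every orbit. So the distribution
$$
Vw=Xw+P(fw)+Z(gw)-(f_x+g_y)w
$$
equals the right-hand side of \eqref{RicODE}. The terms $g_yw$ cancel, which gives \eqref{Ric}. Integrating \eqref{Ric} over $M$ gives the identity in \eqref{HopfId}. The inequality follows because $a\ge9/10$.
\end{proof}

\subsection{The Inductive Step}
Fix the exponents
$$
\theta=\frac1{\tau+3},\qquad \kappa=\frac{\theta}{64},\qquad \ell_0=\frac{\tau+10}{\kappa},\qquad k(\ell)=1+\frac{4\ell}{\kappa}.
$$

\begin{proposition}\label{Step}
For every integer $\ell\ge\ell_0$ there is a number $N_*(\ell)$ with the following property. Let $N\ge N_*(\ell)$ and $N_+=N^{1+2\kappa}$. Let $V$ be admissible, with
\begin{equation}\label{HypStep}
|f|_2\le N^{-\ell},\qquad |g|_1\le\tfrac1{10},\qquad |f|_j+|g|_j\le N^{j-1}\quad(2\le j\le k(\ell)).
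\end{equation}
Then there is $U\in C^\infty(M)$ such that, with $f_+$ as in \eqref{Change},
\begin{equation}\label{ConclStep}
|f_+|_2\le N_+^{-\ell-1},\qquad |U|_j\le C_jN_+^{j-\ell/4}\quad\text{for all }j\ge0.
\end{equation}
The constants $C_j$ do not depend on $\ell$, $N$ or $V$.
\end{proposition}

\begin{proof}
Put $\eps=N^{-\ell}$, $k=k(\ell)$ and $K=N^{1+\kappa}$. Then
$$
(N/K)^{k-1}=(K/N_+)^{k-1}=\eps^4.
$$
The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $\ell$. Since $\eps^{-8/k}\le N_+$, interpolation shows that for every $\delta\ge\eps^2$,
\begin{equation}\label{Interp}
\|R\|\lesssim\delta\quad\text{and}\quad\|R\|_k\lesssim N_+^k\qquad\Longrightarrow\qquad\|R\|_4\lesssim N_+^5\,\delta.
\end{equation}

\step{Step 1: An approximate solution in $L^2$.}
Let $w$ be given by Lemma \ref{HopfLemma}, and let $c=\int w$. Then $|c|\le\|w\|\le3\eps$ and $\|E\|_{-2}\lesssim\eps^2$. Equation \eqref{Ric} splits into
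$$
X\bar w=\bar E,\qquad L_gw^\circ=f^\circ-g^\circ\bar w+Z^{-1}E^\circ.
$$
Let $J=J_{\eps^{-\theta}}$. By \eqref{J1}, $\|JE\|_\tau\lesssim\eps^{2-\theta(\tau+2)}=\eps^{1+\theta}$. The first equation and \eqref{Base} then give
\begin{equation}\label{wbar}
\|J\bar w-c\|\lesssim\eps^{1+\theta}.
\end{equation}
Set $w_1=Jw^\circ$ and $F=f^\circ-cg^\circ$. The second equation gives $L_gw_1=F+e_1$, where
$$
e_1=(J-1)f^\circ-[J,g^\circ]\bar w-g^\circ(J\bar w-c)+Z^{-1}JE^\circ-[J,L_g]w^\circ.
$$
By \eqref{J2}, \eqref{J3}, \eqref{wbar} and \eqref{J4}, we have $\|e_1\|\lesssim\eps^{1+\theta}$.

The function $W_1=w_1+c$ satisfies $\|W_1-Jw\|\lesssim\eps^{1+\theta}$. Since $J$ is a contraction and $|\sqrt a|_1\lesssim N$, estimate \eqref{J3} gives
$$
\|\sqrt a\,W_1\|\le\|\sqrt a\,w\|+O(N\eps^{1+\theta}).
$$
Also $\int f_x(w-W_1)=O(\eps^{2+\theta})$, by \eqref{J2} applied to $f_x$. Hence \eqref{HopfId} implies
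\begin{equation}\label{HopfW1}
\int aW_1^2\le2\int f_xW_1+O(N^2\eps^{2+\theta}).
\end{equation}

\step{Step 2: Truncation at a low frequency.}
Set $w_2=J_Kw_1$, and define $e_2$ by $L_gw_2=F+e_2$. By \eqref{J1} and Corollary \ref{Truncation},
\begin{equation}\label{w2}
\|w_2\|_j\le C_jK^j\eps\quad(j\ge0),\qquad \|e_2\|\lesssim\eps^{1+\theta/8}.
\end{equation}
The definition of $e_2$ and \eqref{HypStep} give $\|e_2\|_k\lesssim K^{k+1}\eps+N^{k-1}\lesssim N_+^k$. So \eqref{Interp} yields $\|e_2\|_1\lesssim N_+^5\eps^{1+\theta/8}$.

\step{Step 3: The mean slope is negligible.}
We must still remove the term $cg^\circ$ from $F$. Put $\eta=N_+^5\eps^{2+\theta/8}$. We have $[P,L_g]w_2=(aw_2)^\circ$, and $L_g$ is symmetric. Therefore, for $i=1,2$,
$$
\int aw_iw_2=\int w_i\,P(F+e_2)-\int(F+e_i)\,Pw_2=\int(f_x-cg_x)(w_i+w_2)+O(\eta).
$$
Let $W_2=w_2+c$. The functions $w_i$, $f_x$ and $g_x$ have zero mean, so this can be rewritten as
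$$
\int aW_iW_2=\int f_x(W_i+W_2)+c^2+O(\eta),\qquad i=1,2.
$$
We expand the square of $W_1-W_2$ and use these two identities together with \eqref{HopfW1}. All terms containing $f_x$ cancel, and we find
$$
0\le\int a(W_1-W_2)^2\le-c^2+O(\eta).
$$
Hence
\begin{equation}\label{c}
|c|\lesssim N_+^3\eps^{1+\theta/16}.
\end{equation}

\step{Step 4: The change of variable.}
Let $U^\circ=-Z^{-1}w_2$. Then $(X+gZ)U^\circ=-L_gw_2-\overline{gw_2}$, so
$$
f+(X+gZ)U^\circ=b+cg^\circ-e_2,\qquad b=\bar f-\overline{gw_2}.
$$
The function $b$ depends only on $(t,x)$, and it satisfies $\|b\|\le2\eps$ and $\|b\|_k\lesssim K^k$. Write $b=\int b+b'+b''$, where $b'$ collects the nonzero Fourier modes of size at most $N_+$. Then $\|b''\|\lesssim(K/N_+)^k\le\eps^4$.

Let $\bar U$ be the solution of $X\bar U=-b'$ with zero mean, and put $U=\bar U+U^\circ$. By \eqref{Base} and \eqref{w2},
$$
\|U\|_j\le C_jN_+^{j+\tau}\eps,
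$$
with constants independent of $\ell$. Since $\eps\le N_+^{-\ell/2}$ and $\tau+2\le\ell/4$, the bound on $U$ in \eqref{ConclStep} follows by Sobolev embedding.

We now have
$$
f+VU=\int b+R,\qquad R=b''+cg^\circ-e_2+fU_x.
$$
By \eqref{w2} and \eqref{c}, $\|R\|\lesssim N_+^{\tau+3}\eps^{1+4\kappa}$. The formula $R=f+VU-\int b$ gives $\|R\|_k\lesssim N_+^k$. Moreover $\eps^{1+4\kappa}=N_+^{-\ell}N^{-2\kappa\ell}\le N_+^{-\ell-\kappa\ell}$ and $\kappa\ell\ge\tau+10$. So \eqref{Interp} gives
$$
|R|_2\lesssim\|R\|_4\lesssim N_+^{\tau+8}\eps^{1+4\kappa}\le N_+^{-\ell-2}.
$$
For large $N$ we have $|U|_2\le1/2$. The field $(\Phi_U)_*V$ is admissible, so $f+VU$ vanishes somewhere, and $|\int b|\le|R|_0$. By \eqref{Comp} we conclude that $|f_+|_2\lesssim N_+^{-\ell-2}$. This proves \eqref{ConclStep} if $N_*(\ell)$ is large enough.
\end{proof}

\subsection{Convergence: Proof of Theorem \ref{Reduction}}
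Let $N_0\ge N_*(\ell_0)$ be large, and set
$$
N_{n+1}=N_n^{1+2\kappa},\qquad r=k(\ell_0),\qquad \eps_0=N_0^{-\ell_0}.
$$
We construct admissible fields $V_n=X+f_nP+g_nZ$, starting from $V_0=V$. Call $\ell$ \emph{available at stage $n$} if $N_n\ge N_*(\ell)$ and $V_n$ satisfies \eqref{HypStep} with $N=N_n$. By assumption, $\ell_0$ is available at stage $0$.

Suppose that $\ell_0$ is available at stage $n$. Let $\ell_n$ be the largest available integer in $[\ell_0,\ell_0+n]$. Apply Proposition \ref{Step} with $\ell=\ell_n$ to obtain $U_n$, and put $V_{n+1}=(\Phi_{U_n})_*V_n$. We have $|U_n|_j\le C_jN_{n+1}^{j-4}$, so \eqref{Change} and \eqref{Comp} give
$$
|g_{n+1}|_1\le|g_n|_1+CN_{n+1}^{-1},\qquad
|f_{n+1}|_j+|g_{n+1}|_j\le C_j\big(|f_n|_j+|g_n|_j+N_{n+1}^{j-3}\big).
$$
For $j\ge2$, the numbers $B_{j,n}=N_n^{1-j}(|f_n|_j+|g_n|_j)$ therefore satisfy
\begin{equation}\label{Bjn}
B_{j,n+1}\le C_jN_n^{-2\kappa}(B_{j,n}+1).
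\end{equation}
If $N_0$ is large enough, it follows by induction that $|g_n|_1\le1/10$ and $B_{j,n}\le1$ for $2\le j\le r$. Together with \eqref{ConclStep}, this shows that $\ell_0$ is available at every stage.

We claim that $\ell_n\to\infty$. By \eqref{Bjn}, $B_{j,n}\to0$ for every fixed $j\ge2$. Suppose that $\ell_n\ge\ell$ for all large $n$. Then \eqref{ConclStep} gives $|f_n|_2\le N_n^{-\ell-1}$ for all large $n$, so $\ell+1$ is available at all large stages. The claim follows by induction on $\ell$.

By \eqref{ConclStep}, $\sum_n|U_n|_j<\infty$ for every $j$, and $\sum_n|U_n|_1$ is small. Write $\Phi_{U_n}\circ\dots\circ\Phi_{U_0}=\Phi_{S_n}$. Then $S_n=S_{n-1}+U_n\circ\Phi_{S_{n-1}}$, so
$$
|S_n-S_{n-1}|_j\le C_j\big(|U_n|_j+|U_n|_1|S_{n-1}|_j\big).
$$
Hence $|S_n|_1\le1/2$ for all $n$, and $S_n$ converges in $C^\infty$ to a function $U$. The fields $V_n$ converge to $(\Phi_U)_*V$, and $f_n\to0$. This proves Theorem \ref{Reduction}.\qed

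\section{Rigidity of Skew Products}\label{sec:5}

\subsection{The Rigidity Theorem}
A \emph{normalized conjugacy} for $V=X+fP+gZ$ is a homeomorphism $H=(t,H_1,H_2)$ of $\R^3$ that commutes with $\Gamma$ and conjugates the flow of $V$ to that of $X$. For such a map, $H_1-x$ and $H_2-y$ are continuous functions on $M$. Along the orbits of $V$,
\begin{equation}\label{Conj}
\dot H_1=\alpha,\qquad \dot H_2=H_1.
\end{equation}

\begin{theorem}\label{SkewRigid}
Let $V=X+gZ$ be smooth with $|g|_1\le1/10$. Every normalized conjugacy for $V$ is a $C^\infty$ diffeomorphism.
\end{theorem}

Fix such a conjugacy. The flow of $V$ on $M$ is minimal, since that of $X$ is. The invariant function $H_1-x$ is therefore a constant $x_0$. It follows that $H_2(t,x,\cdot)$ is the lift of an increasing circle homeomorphism. Let $\mu_{t,x}=\partial_yH_2(t,x,\cdot)$ be the corresponding probability measure on the fiber over $(t,x)$.

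By \eqref{Conj}, $\varphi^V_s$ sends $\mu_{t,x}$ to $\mu_{t+s,x+s\alpha}$. So the measure $d\mu=dt\,dx\,d\mu_{t,x}$ is invariant. By uniform continuity of $H_2-y$,
\begin{equation}\label{Modulus}
\omega(\eta):=\sup_{t,x,y}\mu_{t,x}\big([y-\eta,y+\eta]\big)\longrightarrow0\qquad\text{as }\eta\to0.
\end{equation}

\subsection{Square Integrability of the Invariant Measure}
\begin{lemma}\label{L2}
The measure $\mu$ has a density $\rho\in L^2(M)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Counting crossings.}
For $h\ne0$, consider the pairs of points $p=(t,x+h,y)$ and $p'=(t,x,y')$ of $M$. The probability measure
$$
d\nu_h=dt\,dx\,d\mu_{t,x+h}(y)\,d\mu_{t,x}(y')
$$
on these pairs is invariant under the flow. The difference $z=y-y'\in\R/\Z$ is well defined, and we write $|z|$ for its distance to $0$. Along the flow,
$$
\dot z=h+g(p)-g(p'),\qquad\text{so}\qquad \frac{\dot z}{h}\ge\frac12-\frac{|z|}{|h|}.
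$$
Both marginals of $\nu_h$ equal $\mu$, so $\int\dot z\,d\nu_h=h$.

Let $Q\ge0$ be a continuous function on $\R/\Z$ with integral $1$. Then $Q-1$ is the derivative of a periodic function, and invariance of $\nu_h$ gives $\int Q(z)\dot z\,d\nu_h=h$. Therefore
\begin{equation}\label{Cross}
I(h):=\int Q(z)\,d\nu_h\le2+\frac2{|h|}\int|z|\,Q(z)\,d\nu_h.
\end{equation}

\step{Step 2: A logarithmic kernel.}
Let $\Delta_s(z)=s^{-1}(1-|z|/s)_+$. For $0<\eta<1/2$ choose
$$
Q=\frac1{\log(1/\eta)}\int_{\eta^2}^\eta\Delta_s\,\frac{ds}s.
$$
This function is supported in $\{|z|\le\eta\}$. It satisfies $Q\le\eta^{-2}$ and $|z|Q(z)\le1/\log(1/\eta)$. By \eqref{Cross},
$$
I(h)\le\min\Big(\eta^{-2},\ 2+\frac{2\omega(\eta)}{|h|\log(1/\eta)}\Big).
$$
Use the first bound for $|h|\le\eta^3$ and the second elsewhere. For $0<\delta<1/2$ we obtain
\begin{equation}\label{Avg}
\int\Delta_\delta(h)I(h)\,dh\le2+\frac{2\eta+12\,\omega(\eta)}{\delta}.
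\end{equation}

\step{Step 3: Positivity.}
For fixed $t$, the slice of $M$ is the flat torus $\R^2/\Lambda_t$ of area one, where $\Lambda_t=\Z(1,t)+\Z(0,1)$. It carries the probability measure $d\mu_t=dx\,d\mu_{t,x}$. The $\Lambda_t$-periodization of $\Delta_\delta(x)Q(y)$, with $Q$ regarded as a function supported in $[-\eta,\eta]$, is continuous and has nonnegative Fourier coefficients. Its Fourier series therefore converges absolutely, and the left-hand side of \eqref{Avg} equals
$$
\int_0^1\sum_{\zeta\in\Lambda_t^*}\widehat{\Delta_\delta}(\zeta_1)\,\widehat Q(\zeta_2)\,|\widehat{\mu_t}(\zeta)|^2\,dt.
$$
Here $\Lambda_t^*$ is the dual lattice. All terms are nonnegative, and $\widehat Q$ and $\widehat{\Delta_\delta}$ tend pointwise to $1$ as $\eta$ and $\delta$ tend to $0$. Let first $\eta\to0$, using \eqref{Modulus}, and then $\delta\to0$. Fatou's lemma gives $\int_0^1\sum_\zeta|\widehat{\mu_t}(\zeta)|^2\,dt\le2$, which proves the lemma.
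\end{proof}

\subsection{Additional Regularity: Proof of Theorem \ref{SkewRigid}}
We have $\bar\rho=1$, and invariance of $\mu$ reads $X\rho+Z(g\rho)=0$. Equivalently,
$$
L_g(\rho-1)=-g^\circ.
$$
By Lemma \ref{L2} and Corollary \ref{Regularity}, $\rho$ is smooth. Since $V\rho=-g_y\rho$, its zero set is closed and invariant, hence empty by minimality. So $\rho>0$.

Let $v=H_2-y$. Then $v^\circ=Z^{-1}(\rho-1)$ is smooth. By \eqref{Conj}, the function $X\bar v=x_0-g-Vv^\circ$ is smooth, so $\bar v$ is smooth by \eqref{Base}. Thus $H=(t,x+x_0,y+v)$ is a smooth homeomorphism with Jacobian $\rho>0$.\qed

\section{Proof of Theorem \ref{Main}}\label{sec:6}

\subsection{Absence of Conjugate Points}
\begin{lemma}\label{NoConj}
Let $V=X+fP+gZ$ be smooth with $|g_x|_0<1$. If $V$ has a normalized conjugacy, then $V$ is admissible.
\end{lemma}

\begin{proof}
Property (b) follows from \eqref{Conj}, because $H_1-x$ is bounded.

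Consider two distinct orbits $(t,x(t),y(t))$ and $(t,x'(t),y'(t))$ in $\R^3$, and let $z=y-y'$. At a zero of $z$ we have $x\ne x'$, and
$$
\dot z=x-x'+g(t,x,y)-g(t,x',y)\ne0.
$$
So all zeros of $z$ are simple. By \eqref{Conj}, the difference $h$ between the values of $H_1$ on the two orbits is constant, and the difference between the values of $H_2$ is $ht+h_0$ for a constant $h_0$. Hence
$$
x(t)-x'(t)=h+O(1),\qquad z(t)=ht+h_0+O(1),
$$
with errors bounded independently of $t$ and of the two orbits.

Consider the set of pairs of orbits with $h>0$. On it, the zeros of $z$ stay locally uniformly in a compact interval. Since they are simple, their number is finite and locally constant. This set of pairs is connected, because $H$ identifies it with a half-space of $\R^4$. When $h$ is large, $\dot z>0$ at all times, so $z$ has exactly one zero. Therefore $z$ has exactly one zero whenever $h>0$, and by symmetry whenever $h\ne0$. The pairs with $h\ne0$ are dense, and having two simple zeros is an open condition. So $z$ has at most one zero for every pair of distinct orbits.

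Finally, let $(\delta x,\delta y)$ be a nonzero solution of \eqref{Jacobi}. The zeros of $\delta y$ are simple, since $1+g_x\ne0$. The function $\delta y$ is a locally uniform limit of rescaled differences $z$. If it had two zeros, so would one of these differences. This proves (a).
\end{proof}

\subsection{Conclusion}
Let $V$ and $H$ be as in Theorem \ref{Main}. Lift $H$ to a homeomorphism of $\R^3$ commuting with $\Gamma$. In both cases of the theorem, the lift maps the orbits of $V$ onto those of $X$.

\step{Step 1: Normalization.}
For small $\eps_*$, the function $dt(V)$ is positive and
$$
V'=V/dt(V)=X+fP+gZ,\qquad |f|_r+|g|_r\le\eps_0.
$$
The first component of $H$ is $t+\sigma$, where $\sigma$ is continuous on $M$. Define
$$
H'(p)=\varphi^X_{-\sigma(p)}(H(p)).
$$
This map is continuous, commutes with $\Gamma$ and preserves $t$. It induces the same bijection between orbits as $H$ does. The orbits of $V'$ and of $X$ are both parametrized by $t$, so $H'$ is a bijection conjugating $V'$ to $X$. Since $M$ is compact, $H'$ is a homeomorphism. Thus it is a normalized conjugacy for $V'$.

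\step{Step 2: Smoothness of the normalized conjugacy.}
By Lemma \ref{NoConj}, $V'$ is admissible. Theorem \ref{Reduction} gives a smooth diffeomorphism $\Phi_U$ with $(\Phi_U)_*V'=X+g_\infty Z$. The map $H'\circ\Phi_U^{-1}$ is a normalized conjugacy for this skew product, so it is a smooth diffeomorphism by Theorem \ref{SkewRigid}. Hence $H'$ is a smooth diffeomorphism. It carries $V$ to a positive smooth multiple of $X$, which proves assertion (2).

\step{Step 3: The time-change.}
Suppose now that $H$ is a conjugacy. The remaining argument is linear, as in \cite{FK}. The function $t+\sigma$ increases at unit speed along $V$. So the continuous function $\sigma'=\sigma\circ(H')^{-1}$ satisfies
$$
1+X\sigma'=\frac1{dt(V)}\circ(H')^{-1},
$$
and the right-hand side is smooth and positive. Corollary \ref{Regularity} with $g=0$ shows that $(\sigma')^\circ$ is smooth, and \eqref{Base} shows that $\overline{\sigma'}$ is smooth. The homeomorphism $H\circ(H')^{-1}$ is the map $p\mapsto\varphi^X_{\sigma'(p)}(p)$. It is smooth, with Jacobian $1+X\sigma'>0$. Therefore $H$ is a $C^\infty$ diffeomorphism, which proves assertion (1).\qed

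\appendix
\section{Commutator Expansion}
We record the standard expansion used in Part \ref{Part1}.

\begin{lemma}\label{Expansion}
Let $D$ be a self-adjoint operator, let $\chi$ be a smooth function with $\chi'\in C_c^\infty(\R)$, and let $K\ge1$.
\begin{enumerate}
\item Let $G$ be a bounded operator such that $G(s)=e^{isD}Ge^{-isD}$ is of class $C^k$ in operator norm, where $k\ge1$. Then
$$
\Big\|[\chi(D/K),G]-\sum_{j=1}^{k-1}\frac{(-i)^j}{j!\,K^j}G^{(j)}(0)\,\chi^{(j)}(D/K)\Big\|\le C_{k,\chi}K^{-k}\|G^{(k)}(0)\|.
$$
\item Let $L$ be a self-adjoint operator with $e^{isD}Le^{-isD}=L+s$ for all $s$. Then $\chi(D/K)$ preserves the domain of $L$, and $[\chi(D/K),L]=-iK^{-1}\chi'(D/K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume first that $\chi$ has compact support, and write $\chi(\xi)=\int\widehat\chi(s)e^{is\xi}\,ds$. Then
$$
\chi(D/K)\,G=\int\widehat\chi(s)\,G(s/K)\,e^{isD/K}\,ds.
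$$
The norm of $G^{(k)}(s)$ does not depend on $s$. Taylor's formula therefore gives (1), with constant $\|\widehat{\chi^{(k)}}\|_{L^1}/k!$. The same computation gives (2), since $L$ is closed.

In general, apply this to $\chi(\xi)\beta(\xi/R)$ and let $R\to\infty$. For large $R$, the $k$-th derivative of this function is $\chi^{(k)}(\xi)+R^{-k}\vartheta(\xi/R)$, with a fixed $\vartheta\in C_c^\infty(\R)$. So the constants remain bounded. All the functions of $D$ involved converge strongly, and $L$ is closed, so both assertions pass to the limit.
\end{proof}

\end{document}
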